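\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\STAB}{STAB}
\DeclareMathOperator{\FRAC}{FRAC}

\begin{document}

\title{Coloring graphs with no complete t-minor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A graph is t-perfect if one round of Chvátal--Gomory cuts turns its edge relaxation into its stable set polytope. Chudnovsky, Cook, Davies, Oum, and Tan proved that such graphs have bounded chromatic number. We show that the same holds for any fixed number of rounds, and also for split cuts and for the Lovász--Schrijver and Sherali--Adams linear programming hierarchies.

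These results follow from a Hadwiger-type theorem: for every $n$, every graph of sufficiently large chromatic number contains $K_n$ as a t-minor.
\end{abstract}

\section{Introduction}

The \emph{stable set polytope} $\STAB(G)$ of a graph $G$ is the convex hull of the characteristic vectors of its stable sets. Its most basic relaxation is the \emph{edge relaxation}
\[
\FRAC(G)=\{x\in[0,1]^{V(G)} : x_u+x_v\le 1 \text{ for all } uv\in E(G)\},
\]
which is exact precisely for bipartite graphs. Integer programming offers several general procedures that strengthen a relaxation in rounds, among them the Chvátal--Gomory closure, the split closure~\cite{CKS}, and the linear hierarchies of Lovász and Schrijver~\cite{LS} and of Sherali and Adams~\cite{SA}. The \emph{rank} of $G$ with respect to such a procedure is the number of rounds needed to get from $\FRAC(G)$ to $\STAB(G)$. One Chvátal--Gomory or Lovász--Schrijver round adds exactly the odd cycle inequalities~\cite{GSc,LS}. Thus the graphs of rank at most one are the \emph{t-perfect} graphs of Chvátal~\cite{Chv}.

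Shepherd asked whether t-perfect graphs are 4-colorable~\cite[8.14]{JT}. For three decades it was not known whether any number of colors suffices. Chudnovsky, Cook, Davies, Oum, and Tan~\cite{CCDOT} proved that 199053 colors do, and Novaković and Weltge~\cite{NW} lowered this to 130. Both proofs search for an odd wheel as a t-minor, which is an obstruction to rank one only. They leave open whether bounded chromatic number is a peculiarity of odd cycle inequalities or a consequence of bounded rank. We show that it is the latter.

\begin{theorem}\label{thm:rank}
For every $k$ there is a $c$ such that every graph whose Chvátal--Gomory, split, Lovász--Schrijver, or Sherali--Adams rank is at most $k$ is $c$-colorable.
\end{theorem}

The reason is purely combinatorial. We recall the definition of t-minors in Section~\ref{sec:basics}.

\begin{theorem}\label{thm:main}
For every $n$ there is an $f(n)$ such that every graph with no $K_n$ t-minor is $f(n)$-colorable.
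\end{theorem}

Equivalently, a class closed under t-minors has bounded chromatic number if and only if it has bounded clique number. Since $K_4$ is an odd wheel, the case $n=4$ bounds the chromatic number of all graphs with no odd wheel t-minor, which was left open in~\cite{CCDOT} for graphs with triangles. A $K_n$ t-minor is a special odd $K_n$ minor, so Theorem~\ref{thm:main} also strengthens the qualitative form of the coloring theorem for odd minors~\cite{GGRSV}. One cannot replace $K_n$ by an arbitrary graph, even in triangle-free graphs; see~\cite{CCDOT,PKK}. Our function $f$ grows very quickly. We do not improve the bound of 130, and the 4-colorability of t-perfect graphs remains open.

Following a strategy of Scott~\cite{Sco}, we first bound the chromatic number of balls. We then show that a graph with large chromatic number, in which balls have small chromatic number, contains \emph{every} given graph as a t-minor. The closest earlier results are recent theorems on the asymptotic dimension of graphs with an excluded induced or fat minor, proved for string graphs and planar graphs, respectively, in~\cite{HIMW} and for all graphs in~\cite{Coarse}. These yield induced minors under the same hypothesis. A t-minor additionally requires control of parities: bipartite graphs can have arbitrary induced minors, but no $K_3$ t-minor. Our proof does not use these theorems. It does borrow iterated levelings from~\cite{KPR}, an argument about gradings from~\cite{CSSS}, which also underlies~\cite{CCDOT,NW}, and an interval argument from~\cite{McG}.

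We may also start from the \emph{clique relaxation}, which has the constraint $\sum_{v\in K}x_v\le1$ for every clique $K$. The following extends the $\chi$-boundedness of h-perfect graphs~\cite{CCDOT}.

\begin{corollary}\label{cor:clique}
If $k$ rounds of one of the four procedures turn the clique relaxation of $G$ into $\STAB(G)$, then $\chi(G)$ is bounded by a function of $k$ and $\omega(G)$.
\end{corollary}

Section~\ref{sec:basics} reduces all these statements to Theorem~\ref{thm:local}. Section~\ref{sec:frame} derives that theorem from two lemmas, which are proved in Sections~\ref{sec:gadgets} and~\ref{sec:links}.

\section{Ranks, balls, and complete t-minors}\label{sec:basics}

Graphs are finite and simple. If $N(v)$ is stable, the \emph{t-contraction} at $v$ merges $N[v]$ into a single vertex. A \emph{t-minor} is the result of a sequence of vertex deletions and t-contractions~\cite{GSh}. We write $\chi(X)$ for $\chi(G[X])$ and $N^r[X]$ for the set of vertices at distance at most $r$ from $X$. Two vertex sets \emph{touch} if they intersect or are joined by an edge, and are \emph{anticomplete} otherwise. We identify paths with their vertex sets when convenient.

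The split closure of a polytope $P$ is the intersection, over all integral $(\pi,\pi_0)$, of the convex hulls of $P\setminus\{x:\pi_0<\pi x<\pi_0+1\}$. The $k$-th Sherali--Adams relaxation consists of the vectors $(\ell(x_v))_v$, where $\ell$ is a linear functional on polynomials modulo $x_v^2=x_v$ with $\ell(1)=1$ that is nonnegative on every product of a defining inequality with at most $k$ literals $x_v$ or $1-x_v$. The next proposition combines the argument of~\cite{GSh} with standard rank estimates for cliques.

\begin{proposition}\label{prop:rank}
If $G$ has a $K_n$ t-minor and one of its four ranks is at most $k$, then $n\le 2^{k+1}$.
\end{proposition}

\begin{proof}
The split closure is contained in the Chvátal--Gomory closure, and each Sherali--Adams relaxation is contained in the corresponding Lovász--Schrijver relaxation~\cite{Lau}. So it suffices to consider split and Sherali--Adams ranks.

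Neither rank increases under t-minors. Let $G'$ arise from $G$ by deleting $v$, or by t-contracting at a non-isolated vertex $v$ to create a vertex $\tilde v$. Define $\Phi\colon\mathbb R^{V(G')}\to\mathbb R^{V(G)}$ by $x_v=0$ in the first case, and by $x_v=1-x_{\tilde v}$ and $x_u=x_{\tilde v}$ for $u\in N(v)$ in the second, keeping all other coordinates. This substitution turns each inequality of $\FRAC(G)$ into one of $\FRAC(G')$ or a trivial one, splits into splits, and literals into literals or constants. Hence $\Phi$ maps the $k$-th relaxation of $G'$ into that of $G$. The image of $\Phi$ meets $\STAB(G)$ in a face, namely $\Phi(\STAB(G'))$. Thus exactness for $G$ implies exactness for $G'$, and we may assume that $G=K_n$.

The functional with $\ell(x_v)=1/(k+2)$ that vanishes on multilinear monomials of degree at least two is feasible for the $k$-th Sherali--Adams relaxation. So exactness gives $n\le k+2\le 2^{k+1}$.

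For splits, we claim that if $P$ contains $\STAB(K_n)$ and $[0,\alpha]^n$, then its split closure contains $[0,\alpha/2]^n$. Let $x\in[0,\alpha/2]^n$ with $\pi_0<\pi x<\pi_0+1$. By symmetry, assume $\pi_0\ge0$. If $2\pi x\ge\pi_0+1$, write $x$ as the midpoint of $0$ and $2x$. Otherwise $\pi_0=0$ and $2\pi x<1$. Decrease coordinates of $2x$ with $\pi_i\ge1$ until reaching a point $y\ge0$ with $\pi y=0$. The total decrease is less than one, so $x$ is the midpoint of $y$ and a point of $\STAB(K_n)$. This proves the claim. After $k$ rounds we still have $[0,2^{-k-1}]^n$, and so $n\le2^{k+1}$.
\end{proof}

Theorem~\ref{thm:rank} follows from Theorem~\ref{thm:main} and Proposition~\ref{prop:rank}. In the setting of Corollary~\ref{cor:clique}, the rank of $G$ is at most $k+\omega(G)$. For the three iterated procedures, this holds because $\omega(G)$ rounds generate all clique inequalities. For Sherali--Adams, a feasible functional for $k+\omega(G)$ rounds vanishes on the relevant monomials that contain an edge. It therefore takes the same value on $M\cdot(1-\sum_{v\in K}x_v)$ as on $M\cdot\prod_{v\in K}(1-x_v)$, for every clique $K$ and every product $M$ of at most $k$ literals. So the corollary follows as well.

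We turn to Theorem~\ref{thm:main}. Suppose a vertex set induces a connected bipartite graph with sides $A\neq\emptyset$ and $A'$, and no vertex of $A'$ has a neighbor outside this set. Then t-contracting at the vertices of $A'$ one by one shrinks the set to a single vertex. This observation controls balls.

\begin{lemma}\label{lem:balls}
Suppose that every graph with no $K_{n-1}$ t-minor is $c$-colorable. If $G$ has no $K_n$ t-minor, then $\chi(N^r[v])$ is bounded by a function of $r$ and $c$ for every vertex $v$.
\end{lemma}

\begin{proof}
Let $L_i$ be the set of vertices at distance $i$ from $v$, and suppose that each $L_i$ with $i<r$ is properly colored with $c_i$ colors. For $x\in L_r$, choose a shortest $vx$-path and record the sequence of colors on its first $r$ vertices. Let $C\subseteq L_r$ consist of the vertices with a given sequence. The union of their paths, without $C$, is connected and meets each level in a stable set. Hence it is bipartite according to the parity of the level, and only its last level has neighbors in $C$. Deleting all other vertices and shrinking this set, we obtain $G[C]$ together with a universal vertex. Therefore $\chi(C)\le c$ and $\chi(L_r)\le c\,c_0\cdots c_{r-1}$. The lemma follows by induction on $r$.
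\end{proof}

Our main technical result is the following.

\begin{theorem}\label{thm:local}
For every graph $H$ there is a $\rho$ such that for every $\tau$ there is a $c$ with the following property. If $\chi(G)>c$ and $\chi(N^\rho[v])\le\tau$ for all $v\in V(G)$, then $H$ is a t-minor of $G$.
\end{theorem}

Theorem~\ref{thm:main} follows by induction on $n$, the case $n\le2$ being trivial. Indeed, take $\rho$ for $H=K_n$, let $\tau$ be given by Lemma~\ref{lem:balls} for $r=\rho$ and $c=f(n-1)$, and apply Theorem~\ref{thm:local}.

\section{Constructing a given t-minor}\label{sec:frame}

We will assemble an induced subdivision of a cubic graph from three kinds of pieces. \emph{Forks} provide the branch vertices, \emph{switches} let us choose parities, and \emph{links} connect them.

Fix a cubic graph $H'$ containing $H$ as a minor, and put
\[
g=|V(H')|+|E(H')|,\quad b=3g+2,\quad N=4|E(H')|,\quad \sigma=2N+10,\quad \lambda=4^N2^{2N^2}.
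\]
By Ramsey's theorem, choose $m$ so that every 2-coloring of the pairs of $\{b+\sigma,b+2\sigma,\dots\}\cap[1,m]$ has a monochromatic set of size $(N+1)\lambda+1$. Let $\Delta=2m+3$ and $\rho=6\Delta$. All these numbers depend only on $H$.

From now on, all balls of radius $\rho$ in $G$ are $\tau$-colorable. This property passes to induced subgraphs and implies $\omega(G)\le\tau$. By induction on $\omega(G)$, we may assume that there is a constant $\kappa$ such that
\begin{equation}\label{eq:kappa}
\chi(X)\le\kappa\quad\text{whenever }\omega(G[X])<\omega(G).
\end{equation}
We call a vertex set \emph{large} if its chromatic number is sufficiently large. A statement that obtains a large set $D'$ from every large set $D$ means: for every $c'$ there is a $c$, depending only on $c',H,\tau,\kappa$, such that $\chi(D)\ge c$ allows us to achieve $\chi(D')\ge c'$. We use such statements only a bounded number of times. For example, a large set stays large when boundedly many balls of radius $\rho$ are removed, and a linearly ordered large set splits into any fixed number of large intervals.

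Distances refer to $G$ unless stated otherwise. Two vertices or sets are \emph{far} if their distance is at least $\Delta$, and a set is \emph{scattered} if its vertices are pairwise far.

\begin{lemma}\label{lem:row}
Let $1\le r\le m$. Every large set $D$ has a large subset $D'$ for which there is a connected set $Y\subseteq N^r[D]$ with $\dist(x,Y)=r$ for all $x\in D'$.
\end{lemma}

\begin{proof}
Take a component of $G[N^r[D]]$ whose intersection with $D$ has chromatic number $\chi(D)$. Let $L_0,L_1,\dots$ be its breadth-first levels from some vertex. For some $d$, the set $D'=D\cap L_d$ has $\chi(D')\ge\chi(D)/2>\tau$, and so $d>r$. Take $Y=L_0\cup\dots\cup L_{d-r}$. The distances are as claimed because every path of length at most $r$ starting in $D$ stays in $N^r[D]$.
\end{proof}

Assume that $D_{m+1}=V(G)$ is large. For $r=m,\dots,1$, apply Lemma~\ref{lem:row} to $D_{r+1}$, obtaining $D_r$ and a connected set $Y_r$, which we call a \emph{row}. Define the \emph{height} of a vertex by
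\[
h(v)=\max_{1\le r\le m}\ \min\{r,\dist(v,D_r)\}.
\]
The heights of adjacent vertices differ by at most one, and $h=0$ on $D_1$. Moreover, $h=r$ on $Y_r$: the $r$-th term equals $r$, and the later terms are at most $r$ since $Y_r\subseteq N^r[D_{r+1}]$.

For $x\in D_1$, fix a shortest path $L_r(x)$ from $x$ to $Y_r$ for each $r$. These are the \emph{legs} of $x$, and $Z_x$ denotes their union. Along $L_r(x)$ the heights are $0,1,\dots,r$, so each vertex of a leg has distance exactly its height from $D_1$. If $x$ and $y$ are far, then no vertex touches both $Z_x$ and $Z_y$. A \emph{stub} of $x$ is an initial segment of length $b$ of a leg of $x$, and its \emph{tip} is its vertex of height $b$.

Pass to a large set $D_0\subseteq D_1$ such that, for all $r$ and $s$, whether $L_r(x)$ touches $Y_s$ does not depend on $x\in D_0$. Let $F$ be a vertex set, and let its \emph{terminals} be a scattered subset of $D_0$.
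\begin{itemize}
\item $F$ is a \emph{switch} if it has two terminals and, for every choice of one stub of each, the union of $F$ and the stubs contains induced paths of both parities between the two tips.
\item $F$ is a \emph{fork} if it has three terminals and, for every choice of one stub of each, the union of $F$ and the stubs contains an induced tree containing the three tips.
\end{itemize}

\begin{lemma}\label{lem:gadget}
Let $2\le r\le b-3$ and let $D\subseteq D_0$ be large. There are a switch $F\subseteq N^{r+1}[D]$ with terminals in $D$ and a large set $D^+\subseteq D$, far from these terminals, such that $F$ is anticomplete to $Z_y\cup N^{r-2}[y]$ for all $y\in D^+$. The same holds with a fork in place of a switch.
\end{lemma}

\begin{lemma}\label{lem:link}
Let $T\subseteq D_0$ be a scattered set of size $N$, let $M$ be a partition of $T$ into pairs, and let $D\subseteq D_0$ be large and far from $T$. There are pairwise anticomplete connected sets $K_e$, $e\in M$, such that $K_e$ contains a stub of each vertex of $e$, and every other vertex of $K_e$ has height greater than $b$ or lies in $Z_x$ for some $x\in D$.
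\end{lemma}

We first show how the two lemmas fit together.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Starting with $D_0$, apply Lemma~\ref{lem:gadget} for $r=3g-1,3g-4,\dots,2$, each time to the set $D^+$ from the previous step. In this way, produce a fork for every vertex of $H'$ and a switch for every edge. Each of these sets has height at most $b-2$ and is anticomplete to the others, to $Z_x$ for every terminal $x$ of another, and to $Z_x$ for every $x$ in the final large set $D$. The set $T$ of all $N$ terminals is scattered and far from $D$.

For each edge $uv$ of $H'$, pair one terminal of its switch with a terminal of the fork of $u$, and the other with a terminal of the fork of $v$, using each terminal once. Apply Lemma~\ref{lem:link}, and take a shortest path in each $K_e$ between its two tips. Vertices of $K_e$ outside the stubs touch no fork or switch, and touch the stubs only at their tips. Now choose a minimal induced tree for each fork and an induced path for each switch, using the given stubs. The tips are leaves of these trees. The union of all chosen trees and paths is an induced subdivision of $H'$ in which every edge is subdivided. The switches allow us to choose the parity of each subdivided edge independently.

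Fix a model of $H$ in $H'$, consisting of disjoint trees and one connecting edge for each edge of $H$. Make the tree edges even and the connecting edges odd, and delete the rest of the subdivision. Add the interior of each odd path to the tree at one of its ends. We obtain induced trees in each of which only one side has outside neighbors. Shrinking them by t-contractions yields $H$.
\end{proof}

\section{Constructing switches and forks}\label{sec:gadgets}

Both constructions start from a family of paths that have the same parity and avoid the legs of later vertices.

\begin{lemma}\label{lem:paths}
Let $2\le r\le b-3$ and let $D\subseteq D_0$ be large. There are a vertex $q\in D$, a connected set $A$ with $q\in A\subseteq N^{r+1}[q]$, a nonempty set $A_0\subseteq A$, a large set $E\subseteq D$ far from $q$, a function $t\colon E\to\mathbb N$, and for each $x\in E$ an induced path $P_x\subseteq N^{r+1}[D]$ ending in $x$, with penultimate vertex $p(x)$, such that the following hold for all $x,y\in E$.
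\begin{itemize}
\item[a)] All $P_x$ have the same parity and are disjoint from $A\cup Z_q$. Only the first vertex of $P_x$ has neighbors in $A\cup Z_q$, and these neighbors form the set $A_0$.
\item[b)] $P_x-x$ is disjoint from $E$, and $p(x)$ is its only vertex with a neighbor in $E$.
\item[c)] If $t(x)=t(y)$, then $x$ and $y$ are neither adjacent nor far. If $t(x)<t(y)$, then $y$ is not adjacent to $p(x)$.
\item[d)] If $t(x)<t(y)$ and $x,y$ are far, then $P_x$ is anticomplete to $Z_y\cup N^{r-2}[y]$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:row} to $D$ and $r$ to obtain $D'$ and $Y$. The vertices of $Y$ have height at most $r$. Pick $q\in D'$, and let $A$ consist of a shortest path from $q$ to $Y$ and the vertices of $Z_q$ of height at most $r+1$. Let $Y'$ be the set of vertices of $Y$ that touch $A\cup Z_q$. Enumerate $Y$ as $y_1,y_2,\dots$ by nondecreasing distance from $Y'$ in $G[Y]$.

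Say that $y_i$ \emph{reaches} $x\in D'$ if there is a path of length at most $r+2$ from $y_i$ to $x$ whose vertices, except for the last two, have distance at least two from $D'$. A shortest path from $Y$ to $x$ is of this kind. Let $t(x)$ be the least $i$ such that $y_i$ reaches $x$. For $x$ far from $q$, concatenate a shortest path in $G[Y]$ from $Y'$ to $y_{t(x)}$ with a path witnessing that $y_{t(x)}$ reaches $x$. Let $P_x$ be an induced path with the same ends inside this union. Every vertex of $P_x$ is some $y_i$ with $i\le t(x)$ or lies in $N^{r+1}[x]$.

Only the first vertex of $P_x$ touches $A\cup Z_q$. In particular, it does not belong to that set. Its neighbors in $A\cup Z_q$ lie in $A$ because its height is at most $r$. Each fiber of $t$ lies in a ball of radius $r+2$, so it contains no far pair and can be properly $\tau$-colored. By the pigeonhole principle, there is a large set $E\subseteq D'$, far from $q$, on which this color, the parity of $P_x$, and the neighborhood in $A$ of the first vertex of $P_x$ are constant. This gives a), b), and the first part of c). If $y\in E$ is adjacent to $p(x)$, then $y_{t(x)}$ reaches $y$, which gives the second part.

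For d), note that $N^{r+1}[x]$ is anticomplete to $N^m[y]$, and that $Y$ is anticomplete to $N^{r-2}[y]$. If $y_i$ touches a leg of $y$, then it does so at height at most $r+1$, and descending the leg shows that $y_i$ reaches $y$. Hence $i\ge t(y)>t(x)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gadget}]
Apply Lemma~\ref{lem:paths}, and call $y$ \emph{later} than $x$ if $t(y)>t(x)$. As the fibers of $t$ are stable, we can split $E$ into large sets $E_1$ and $E_2$ such that all of $E_2$ is later than all of $E_1$. In both constructions, $F$ will be contained in $A\cup P_u\cup P_v\cup(E_1\cap N^{2\Delta}[v])$ for some equal or adjacent $u,v\in E_1$. Its terminals other than $q$ will lie in $E_1\cap N^{2\Delta}[v]$. By d), the set $D^+=E_2\setminus N^\rho[v]$ is then as required.

\medskip\noindent\textbf{Finding a square edge.}
This step follows an argument of~\cite{CSSS}. Call an edge $uv$ of $G[E_1]$ \emph{square} if $u$ is not adjacent to $p(v)$ and $v$ is not adjacent to $p(u)$. If a clique in $E_1$ has no square edge and $v$ is its latest vertex, then $p(v)$ is adjacent to the whole clique by c). By~\eqref{eq:kappa}, every subset of $E_1$ without a square edge is $\kappa$-colorable.

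Call $v\in E_1$ \emph{active} if it has a neighbor in a connected set $X\subseteq E_1$ of later vertices with $\chi(X)>2\tau$. The inactive vertices induce a $(2\tau+1)$-colorable graph. Otherwise, remove the earliest fiber from a component of larger chromatic number. Some remaining component has chromatic number greater than $2\tau$ and shows that a removed vertex is active.

Thus the active vertices form a large set, in particular one of chromatic number greater than $\tau\kappa$. Hence the graph of square edges on them has a component $C$ that is not $\tau$-colorable. Let $v_0$ be a latest vertex of $C$, and let $X$ witness that it is active. Choose a component $X_0$ of $X\setminus N(v_0)$ with $\chi(X_0)>\tau$, and a vertex $w\in X\cap N(v_0)$ with a neighbor in $X_0$. Put $X_1=X_0$ if $C$ touches $X_0$, and $X_1=X_0\cup\{w\}$ otherwise. Since $C\not\subseteq N(w)$, in both cases some but not all vertices of $C$ have a neighbor in $X_1$. So there is a square edge $uv$ in $C$ such that $v$ has a neighbor in $X_1$ and $u$ has none. All of $X_1$ is later than $u$ and $v$.

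\medskip\noindent\textbf{Constructing a switch.}
Since $\chi(X_1)>\tau$, we can follow a path from $v$ through $X_1$ until it first reaches a vertex $q'$ at distance $\Delta+1$ from $v$. Let $Q$ be this path without $v$. We claim that $F=A\cup P_u\cup P_v\cup Q$ is a switch with terminals $q$ and $q'$.

Let $L$ and $L'$ be stubs of $q$ and $q'$. Take a shortest path $R$ in $A\cup L$ from the tip of $L$ to $A_0$, and a shortest path $R'$ in $Q\cup L'$ from $N(v)$ to the tip of $L'$. By b), c), and d), the set $Q\cup L'$ is anticomplete to $P_u$ and to $P_v-v$. It is also anticomplete to $A\cup L$, as $E$ is far from $q$. Since $uv$ is square, $v$ has no neighbor in $P_u-u$. Together with a), this shows that $R\,P_v\,R'$ and $R\,P_u\,v\,R'$ are induced paths of different parities.

\medskip\noindent\textbf{Constructing a fork.}
Some breadth-first level of a component of $G[E_1]$ has a large component $K$. Choose two vertices of $K$ at distance greater than $\rho$, and a neighbor of each in the preceding level. Join these two neighbors by a shortest path with interior in $K$, and by a shortest path with interior in the levels before theirs. This gives an induced cycle $C$ in $E_1$ with two vertices at distance at least $\rho-2$.

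Let $v$ minimize $t$ on $C$, and let $y\in C$ have distance greater than $2\Delta$ from $v$. By c), the neighbors of $p(v)$ on $C$ form a stable set. If $v$ is the only one, put $c=v$, $P=P_v$, and $C'=C$. Otherwise put $c=p(v)$ and $P=P_v-v$, and let $C'$ consist of $c$ and the subpath of $C$ through $y$ between consecutive neighbors of $c$. In both cases $C'$ is an induced cycle through $c$ and $y$, and $P-c$ is anticomplete to $C'-c$.

Follow $C'$ from $c$ in one direction up to the first vertex $x_1$ at distance $\Delta$ from $v$, and in the other direction up to the first vertex $x_2$ at distance $2\Delta$ from $v$. Call these paths $Q_1$ and $Q_2$. Both stop before $y$, so $Q_1-c$ and $Q_2-c$ are anticomplete. We claim that $F=A\cup P\cup Q_1\cup Q_2$ is a fork with terminals $q,x_1,x_2$.

Let $L,L_1,L_2$ be stubs of these terminals. By c), both $x_i$ are later than $v$. So $L_1$ and $L_2$ are anticomplete to $P_v$ by d). Also, $L_2$ is anticomplete to $Q_1\subseteq N^\Delta[v]$. Let $z$ be the vertex of height one on $L_1$. It is the only vertex of $L_1-x_1$ with neighbors in $E$.
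\begin{itemize}
\item If $z$ has no neighbor in $Q_2$, then $c$ has a neighbor in each of the sets
\[
L\cup A\cup(P-c),\qquad (Q_1-c)\cup L_1,\qquad (Q_2-c)\cup L_2.
\]
\item Otherwise, let $Q_2'$ be $Q_2$ without its first two vertices, which are too close to $v$ to be adjacent to $z$. Then $z$ has a neighbor in each of the sets
\[
L\cup A\cup P\cup Q_1,\qquad L_1\setminus\{x_1,z\},\qquad Q_2'\cup L_2.
\]
\end{itemize}
In either case, the three sets are connected and pairwise anticomplete. Shortest paths through them from $c$ or $z$ to the three tips form the required induced tree.
\end{proof}

\section{Constructing links}\label{sec:links}

We begin with a fact about ordered sets. Two edges $x_1x_3$ and $x_2x_4$ \emph{cross} if $x_1<x_2<x_3<x_4$. The first part of the next lemma is the interval argument of McGuinness~\cite{McG}.

\begin{lemma}\label{lem:cross}
Let $D$ be a large, linearly ordered vertex set. Then $G[D]$ has an edge such that the vertices strictly between its ends form a large set. It also has two crossing edges that are far from each other.
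\end{lemma}

\begin{proof}
Given $c$, partition $D$ greedily into intervals of chromatic number $c$, the last possibly smaller. If $\chi(D)>2c$, some edge joins two distinct nonconsecutive intervals. This proves the first part.

Suppose that no two crossing edges are far. Form $G^*$ from $G[D]$ by turning the four ends of every pair of crossing edges into a clique. Adjacent vertices of $G^*$ have distance at most $\Delta+1$ in $G$. Take a component of $G^*$ whose vertex set is large in $G$, and form its breadth-first levels from its least vertex. Some level $d$ is large in $G$. By the first part, it contains vertices $x<y<z$ with $xz\in E(G)$ and $\dist(x,y)>\rho\ge5(\Delta+1)$.

A shortest path in $G^*$ from $y$ to the root has an edge $ww'$ such that $w$ is strictly between $x$ and $z$ and $w'$ is not. This edge is an edge of $G$ or arises from two crossing edges of $G$. In both cases, one of these edges of $G$ contains $x$ or $z$, or crosses $xz$. Indeed, an edge strictly inside the interval $[x,z]$ cannot cross an edge with both ends outside it. Hence $\dist_{G^*}(w,\{x,z\})\le2$, and $w$ has level at least $d-2$. So $\dist_{G^*}(y,w)\le2$ and $\dist_{G^*}(x,y)\le5$, a contradiction.
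\end{proof}

Let $\ell=N^2+1$. A \emph{coil} in an ordered vertex set is a family of pairwise far edges consisting of
\begin{itemize}
\item edges $l_kr_k$ for $1\le k\le\ell N$, with $l_{\ell N}<\dots<l_1<r_1<\dots<r_{\ell N}$, and
\item two crossing edges between $l_{k+1}$ and $l_k$ for each $k<\ell N$, and two between $l_1$ and $r_1$.
\end{itemize}
Its \emph{exits} are its last $N$ vertices. Every large ordered set contains a coil. To see this, take an edge spanning a large interval, split that interval into two large ones, find two far crossing edges in the first, and continue in the second. After each choice, discard the vertices that are not far from the chosen edges.

An \emph{arc system} of a coil is a family of disjoint pairs of non-exit vertices, called \emph{arcs}, no two of which cross. Note that no exit lies between the ends of an arc.

\begin{lemma}\label{lem:coil}
For every partition of the exits of a coil into pairs, there is an arc system with at most $\lambda$ arcs such that the paths formed by its arcs and the edges of the coil join the exits in the prescribed pairs.
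\end{lemma}

\begin{proof}
Start with the arcs $l_1l_2,l_3l_4,\dots,l_{N-1}l_N$ and $r_kl_{k+N}$ for $k\le(\ell-1)N$. They form $N$ strands, which are joined in pairs at the center and run through $\ell$ groups of $N$ nested edges to the exits. Suppose that $k$ and $k+1$ lie in the same group, which is not the last. Let $x_1<x_2<x_3<x_4$ be the ends of the crossing edges between $l_{k+N}$ and $l_{k+N-1}$. Replace the arcs $r_kl_{k+N}$ and $r_{k+1}l_{k+N+1}$ by
\[
r_kx_4,\qquad r_{k+1}x_3,\qquad x_1l_{k+N},\qquad x_2l_{k+N+1}.
\]
The arcs remain noncrossing, and two neighboring strands are exchanged. We may do this once for each group but the last. Every permutation of $N$ strands is a product of at most $N^2$ such exchanges, and we use at most $2\ell N\le\lambda$ arcs.
\end{proof}

It remains to realize arcs by connected sets. We will see that this can be done along the rows, unless the graph already offers a more direct way to connect any two of $N$ legs.

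\begin{proof}[Proof of Lemma~\ref{lem:link}]
By the choice of $m$ and $D_0$, there is a set $I\subseteq\{b+\sigma,b+2\sigma,\dots\}\cap[1,m]$ of size $(N+1)\lambda+1$ with the following property: for $s<r$ in $I$ and $x\in D_0$, the leg $L_r(x)$ either never touches $Y_s$ or always does. In the first case, assign distinct $r\in I$ to the pairs $e=\{x,y\}$ of $M$ and take $K_e=L_r(x)\cup Y_r\cup L_r(y)$.

So assume the second case, and call $C_x=L_{\max I}(x)$ the \emph{column} of $x$. Split $I\setminus\{\max I\}$ into consecutive groups
\[
I_1<J_1<I_2<\dots<J_{N/2}<I_{N/2+1}
\]
of size $\lambda$. For $j$ in one of these groups, $Y_j$ touches every column, and it does so only at heights $j-1,j,j+1$. Let $U\subseteq D_0$ be such that no vertex of $Y_j$ touches two columns of $U$; for instance, $U$ may be scattered. Define a graph $\Gamma_j(U)$ on $U$ by joining $x$ and $y$ if some path in $Y_j$ touches $C_x$, $C_y$, and no other column of $U$. We call this a \emph{row path} for $xy$. Since $Y_j$ is connected, so is $\Gamma_j(U)$.

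For a group $J$ and $0\le i\le N$, let $B_i(J)$ be the set of vertices with height between $\min J-2i-2$ and $\max J+2i+2$. A \emph{$J$-selector} is a scattered set $X\subseteq D$ of size $N$ such that, for any two vertices of $X$, some connected subset of $B_N(J)$ touches their columns and no other column of $X$. For $k=1,\dots,N/2$, try to choose a $J_k$-selector $X_k$ that is far from all earlier ones.

\medskip\noindent\textbf{Case 1: All choices succeed.}
Put $X_0=T$. We grow a connected set from each vertex of $T$ in order of increasing height. At any time each set is ascending a column, initially its own, and we mark that column by a token.

In phase $k$, at least $4^N$ indices $j\in I_k$ give the same graph $\Gamma_j(X_{k-1}\cup X_k)$. In a connected graph, a placement of indistinguishable tokens can be changed into any other of the same size by sliding tokens to free neighbors. There are at most $4^N$ placements here, so at most $4^N$ slides move all tokens from $X_{k-1}$ into $X_k$. Assign these indices $j$ to the slides in increasing order. For a slide from $x$ to $y$, extend the corresponding set along $C_x$ up to height $j+1$, add a row path for $xy$ in $Y_j$, and continue up $C_y$ from height $j-1$.

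Next, consider the two sets belonging to the $k$-th pair of $M$. Join their current columns inside $B_N(J_k)$ using the selector. End both columns one level above $B_N(J_k)$, and remove their tokens. Each row path or joining set avoids touching all other occupied columns. By the choice of $\sigma$, different operations take place in ranges of heights that are at least two apart. Hence we end with pairwise anticomplete sets $K_e$ as required.

\medskip\noindent\textbf{Case 2: For some $J=J_k$, a large set $D^*\subseteq D$ contains no $J$-selector.}
Write $B_i=B_i(J)$. A \emph{state of order $i$} consists of a scattered set $X\subseteq D^*$ of size $i$, a set $D'\subseteq D^*$ far from $X$, and a nonempty connected set $Q\subseteq B_i$ such that
\begin{itemize}
\item $Q$ touches no column of $X\cup D'$,
\item for each $x\in X$, some vertex of $B_i\cap N[C_x]$ has a neighbor in $Q$, and
\item for each $y\in D'$, there is a route in $B_i$ to $N[C_y]$.
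\end{itemize}
Here a \emph{route} is a path that starts in $Q$ and touches no column of $X$. A single vertex $o$ of a row $Y_j$, $j\in J$, gives a state of order $0$ with $Q=\{o\}$ and the large set $D'=D^*\setminus N^\rho[o]$. There is no state of order $N$, since its set $X$ would be a selector. We show by downward induction on $i$ that there is a constant $a_i$ such that a state of order $i$ with $\chi(D')>a_i$ yields the conclusion of the lemma. So consider a state of order $i<N$ with $D'$ large.

\medskip\noindent\textbf{Ordering the columns.}
Enumerate the vertices reachable by routes in $B_i$, starting with $Q$, so that every initial segment is connected. For $y\in D'$, let $t(y)$ be the index of the first vertex in $N[C_y]$. Order $D'$ by $t$, breaking ties arbitrarily. Far vertices are never tied. Say that $y$ \emph{blocks} $z$ if every route in $B_{i+1}$ to $N[C_z]$ meets $N[C_y]$.

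Let $D_y$ be the set of vertices $z>y$ in $D'$ that are far from $y$ and not blocked by $y$. The sets $X\cup\{y\}$ and $D_y$, together with the first $t(y)-1$ vertices of the enumeration, form a state of order $i+1$. We may therefore assume that $\chi(D_y)\le a_{i+1}$ for all $y\in D'$.

Split $D'$ into $4N^2\lambda+2$ large intervals. Choose a coil in each interval but the last, keeping the coils pairwise far, and let $U$ be the set of all their vertices. Two vertices of $U$ are far unless they are \emph{partners}, that is, ends of the same coil edge. Between any two partners lies a vertex of $U$ that is far from both. As $|U|$ is bounded, the last interval contains a vertex $w$ that is far from $U$ and lies in no $D_y$ with $y\in U$. Thus every vertex of $U$ blocks $w$.

Let $B^+$ be obtained from $B_i$ by allowing one more height at each end, so that $B_{i+1}$ arises from $B^+$ in the same way. We claim the following.
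\begin{itemize}
\item[(i)] No vertex of $B^+$ touches two columns of $U$.
\item[(ii)] If $x<y<z$ lie in $U$ and a connected set $K\subseteq B_i$ touches $C_x$ and $C_z$, then $K$ touches a column of $X\cup\{y\}$.
\end{itemize}
We first prove (ii) when $y$ is far from $x$ and $z$, even for $K\subseteq B^+$. Suppose that it fails. Since $t(x)<t(y)$, there is a route in $B_i$ to $N[C_x]$ that avoids $N[C_y]$. Continuing through $C_x$, $K$, and $C_z$, we reach all of $C_z\cap B^+$ by routes in $B_{i+1}$ that avoid $N[C_y]$. Since $t(y)<t(z)$, we also reach all of $C_y\cap B^+$ by routes in $B^+$ that avoid $N[C_z]$. Now take a route in $B_i$ to $N[C_w]$, and consider its last vertex in $N[C_y]\cup N[C_z]$. This vertex exists as $y$ blocks $w$, and it lies in exactly one of the two sets. Following the route from there shows that $y$ or $z$ does not block $w$, a contradiction.

Statement (i) is clear for far vertices. For partners $x$ and $z$, apply what we just proved to a vertex $y$ between them that is far from both, with $K$ a single vertex touching $C_x$ and $C_z$. Finally, the same argument proves (ii) in general. When $K\subseteq B_i$, it uses only vertices of $B^+$, and there (i) replaces the assumption that $y$ is far from $x$ and $z$.

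\medskip\noindent\textbf{Choosing a coil.}
Let $S=X\cup T$. This set is scattered and far from $U$, and $|S|<2N$. For $j\in J$, consider the connected graph $\Gamma_j=\Gamma_j(U\cup S)$, which is defined by (i). By (ii), its edges within $U$ join only consecutive vertices.

Each $s\in S$ has fewer than $2N$ neighbors in $U$ in $\Gamma_j$. Otherwise $N$ of them are pairwise far, and they form a selector: any two are joined by their row paths to $s$ together with $C_s\cap B_0$. So fewer than $4N^2$ vertices of $U$ have a neighbor in $S$. Each component of $\Gamma_j[U]$ contains such a vertex. Hence at most $4N^2$ consecutive pairs of $U$ are nonadjacent in $\Gamma_j$. As $|J|=\lambda$, one of our $4N^2\lambda+1$ coils has all its consecutive pairs adjacent in every $\Gamma_j$. Fix this coil, and let $W$ be its set of exits.

\medskip\noindent\textbf{Connecting the terminals.}
We first link $T$ to $W$, using $N$ indices $j\in I_{k+1}$ in increasing order. If $T'\subseteq T$ and $W'\subseteq W$ are the vertices not yet linked, then $\Gamma_j(T'\cup W')$ has an edge between $T'$ and $W'$. Form a \emph{piece} from a row path for this edge and its two columns up to height $j+1$. These $N$ pieces are connected and pairwise anticomplete. They define a bijection from $T$ to $W$, which turns $M$ into a pairing of $W$.

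Take an arc system for this pairing from Lemma~\ref{lem:coil}. Assign distinct indices $j\in J$ to its arcs so that an arc nested inside another gets the smaller index. The piece of an arc with ends $x<y$ and index $j$ consists of
\begin{itemize}
\item the columns $C_x$ and $C_y$ up to height $j+1$,
\item row paths witnessing the edges of $\Gamma_j$ between consecutive vertices of $U$ from $x$ to $y$, and
\item the vertices of $C_z$ with heights $j-1,j,j+1$, for all $z\in U$ with $x<z<y$.
\end{itemize}
This set is connected. Its parts of the last two kinds lie at least two levels above every piece with a smaller index. Every piece with a larger index, including each piece linking $T$ to $W$, meets the heights up to $j+2$ only in its two end columns. These belong to vertices of $T$, or to vertices of $U$ outside $[x,y]$. By (i) and the definition of $\Gamma_j$, they do not touch the parts of the last two kinds either.

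Consequently, two pieces touch if and only if they have end columns belonging to two partners. By the choice of the arc system, the components of the union of all pieces join the vertices of $T$ exactly in the pairs of $M$. Each of their vertices lies on a stub contained in a column of $T$, has height greater than $b$, or lies on a column of $D$. These components are the required sets $K_e$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CCDOT} M.~Chudnovsky, L.~Cook, J.~Davies, S.~Oum, and J.~Tan. Colouring t-perfect graphs. arXiv:2412.17735.

\bibitem{CSSS} M.~Chudnovsky, A.~Scott, P.~Seymour, and S.~Spirkl. Induced subgraphs of graphs with large chromatic number. VIII. Long odd holes. \emph{J. Combin. Theory Ser. B}, 140:84--97, 2020.

\bibitem{Chv} V.~Chvátal. On certain polytopes associated with graphs. \emph{J. Combin. Theory Ser. B}, 18:138--154, 1975.

\bibitem{CKS} W.~Cook, R.~Kannan, and A.~Schrijver. Chvátal closures for mixed integer programming problems. \emph{Math. Program.}, 47:155--174, 1990.

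\bibitem{GGRSV} J.~Geelen, B.~Gerards, B.~Reed, P.~Seymour, and A.~Vetta. On the odd-minor variant of Hadwiger's conjecture. \emph{J. Combin. Theory Ser. B}, 99:20--29, 2009.

\bibitem{GSc} A.~M.~H. Gerards and A.~Schrijver. Matrices with the Edmonds--Johnson property. \emph{Combinatorica}, 6:365--379, 1986.

\bibitem{GSh} A.~M.~H. Gerards and F.~B. Shepherd. The graphs with all subgraphs t-perfect. \emph{SIAM J. Discrete Math.}, 11:524--545, 1998.

\bibitem{HIMW} R.~Hickingbotham, F.~Illingworth, P.~Micek, and B.~Walczak. Asymptotic dimension of graphs excluding an induced or fat minor. arXiv:2610.22495.

\bibitem{JT} T.~R. Jensen and B.~Toft. \emph{Graph Coloring Problems}. Wiley, 1995.

\bibitem{KPR} P.~Klein, S.~Plotkin, and S.~Rao. Excluded minors, network decomposition, and multicommodity flow. In \emph{Proc. 25th STOC}, pages 682--690, 1993.

\bibitem{Lau} M.~Laurent. A comparison of the Sherali--Adams, Lovász--Schrijver, and Lasserre relaxations for 0--1 programming. \emph{Math. Oper. Res.}, 28:470--496, 2003.

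\bibitem{LS} L.~Lovász and A.~Schrijver. Cones of matrices and set-functions and 0--1 optimization. \emph{SIAM J. Optim.}, 1:166--190, 1991.

\bibitem{McG} S.~McGuinness. On bounding the chromatic number of L-graphs. \emph{Discrete Math.}, 154:179--187, 1996.

\bibitem{NW} M.~Novaković and S.~Weltge. Coloring t-perfect graphs with fewer colors. arXiv:2607.05961.

\bibitem{Coarse} On the coarse Hadwiger conjecture and Scott's conjecture. Preprint, arXiv:2612.40211.

\bibitem{PKK} A.~Pawlik, J.~Kozik, T.~Krawczyk, M.~Lasoń, P.~Micek, W.~T. Trotter, and B.~Walczak. Triangle-free intersection graphs of line segments with large chromatic number. \emph{J. Combin. Theory Ser. B}, 105:6--10, 2014.

\bibitem{Sco} A.~Scott. Induced trees in graphs of large chromatic number. \emph{J. Graph Theory}, 24:297--311, 1997.

\bibitem{SA} H.~D. Sherali and W.~P. Adams. A hierarchy of relaxations between the continuous and convex hull representations for zero-one programming problems. \emph{SIAM J. Discrete Math.}, 3:411--430, 1990.

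\end{thebibliography}

\end{document}
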